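\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pf}{Pf}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\jb}[1]{\langle #1\rangle}
\allowdisplaybreaks

\title{Resurgence of the quartic Kontsevich model in four dimensions: Instantons and absence of renormalons}
\author{Claude}
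\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove resurgence of renormalised perturbation theory for the quartic Kontsevich model in spectral dimension four. This covers the self-dual $\lambda\phi^4$-model on four-dimensional Moyal space at finite noncommutativity. With all genera included and the cutoff removed, the Borel transform of every cumulant of the field $\Phi^2$ continues analytically along all paths which avoid the sums of instanton actions. These sums lie on the negative axis, and there are no renormalons. We also prove Lipatov's large-order formula with its exact constant. The proof writes the partition function as a finite Pfaffian over the low modes. The high modes enter through one kernel, whose Borel radius grows like the square of the separating scale.
\end{abstract}

\noindent\textbf{Keywords:} Matrix models, Noncommutative quantum field theory, Resurgence, Renormalons, Large-order behaviour

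\noindent\textbf{MSC Classification:} 81T75, 81T15, 81T32, 40G10

\section{Introduction}

This paper locates the Borel singularities of a just renormalisable quantum field theory in four dimensions. The theory is the \emph{quartic Kontsevich model}, the Hermitian matrix model with action
\begin{equation}\label{action}
S(\Phi)=\Tr\Big(E\Phi^2+\frac{\lambda}{4}\Phi^4\Big),\qquad E=\mathrm{diag}(E_1,E_2,\dots),\quad 0<E_1\le E_2\le\dots
\end{equation}
Its Gaussian part is that of Kontsevich's model \cite{Kon}. If the number of $E_j\le t$ grows like $t^2$, it has the power counting of $\phi^4$ in four dimensions. The main example is the Grosse--Wulkenhaar model on Moyal space \cite{GW} at its self-dual point. We keep the noncommutativity finite, so that ribbon graphs of all genera contribute, and we remove the ultraviolet cutoff.

A perturbation series $f=\sum_k f_k\lambda^k$ in quantum field theory generally diverges. Non-perturbative information is sought in the singularities of its Borel transform
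\[
\hat f(\zeta)=\sum_{k\ge1}f_k\frac{\zeta^{k-1}}{(k-1)!}.
\]
Two kinds were predicted in 1977. \emph{Instantons} \cite{Lip} sit at the actions of classical solutions. \emph{Renormalons} \cite{tH} come from the renormalisation of marginal couplings, and for ordinary $\phi^4_4$ they are expected on the positive axis. A series is \emph{resurgent} in the sense of \'Ecalle \cite{Ec} if $\hat f$ can be continued indefinitely around its singularities. That the series of quantum field theory are resurgent is a common working hypothesis. For ordinary $\phi^4_4$, the rigorous results \cite{dCR,DFR} give holomorphy of $\hat f$ in a disc. We know of no earlier proof of resurgence for the complete series of a non-supersymmetric, just renormalisable theory in four dimensions.

We give such a proof for \eqref{action}. It applies to all cumulants of the field $\Phi^2$, that is, to all derivatives of the free energy with respect to $E$. Among them are the functions $\Omega_{q_1,\dots,q_m}$ which Branahl, Hock and Wulkenhaar \cite{BHW} recognised as the basic quantities of the model.

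For $\lambda<0$, the equation of motion $E\Phi+\Phi E+\lambda\Phi^3=0$ has solutions proportional to the matrix unit $e_{aa}$ and to $e_{ab}+e_{ba}$. They have $\lambda S=-E_a^2$ and $\lambda S=-\frac12(E_a+E_b)^2$, respectively. Put
\begin{equation}\label{Sigma}
\Sigma:=\Big\{\text{finite sums of numbers } -E_a^2 \text{ and } -\tfrac12(E_a+E_b)^2\Big\}\ni 0 .
\end{equation}
We prove the following.
\begin{enumerate}
\item The Borel transform of every renormalised cumulant of $\Phi^2$ continues analytically along every path which avoids $\Sigma$. In particular it is holomorphic on $\C\setminus(-\infty,-E_1^2]$, and there is no renormalon on any sheet (Theorem~\ref{thm:main}).
\item If $E_1<E_2$, as on Moyal space, the first instanton singularity is present. The coefficient of $\lambda^k$ in the renormalised expectation value of $(\Phi^2)_{11}$ is
\begin{equation}\label{lipatov}
\frac{(-1)^k\,k!}{E_1^{2k}}\cdot\frac{\sqrt2\,e^{-2}}{\pi E_1}\prod_{j\ge2}\Big(\frac{E_j+E_1}{E_j-E_1}\,e^{-2E_1/E_j}\Big)\cdot\Big(1+O\big(\tfrac1k\big)\Big).
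\end{equation}
This is Lipatov's formula, and the product is the renormalised fluctuation determinant (Theorem~\ref{thm:lipatov}).
\end{enumerate}

\medskip

The following earlier results lead to this problem. The model is perturbatively renormalisable \cite{GW}, and its $\beta$-function vanishes to all orders \cite{DGMR}. This makes the absence of renormalons plausible. It does not prove it: single graphs of just renormalisable matrix theories can have factorially large amplitudes, see \cite[Sec.~5.5]{GSW} for the cubic case. The planar sector was solved in \cite{GHW,SW} by a rational function $R$, and its four-dimensional limit was computed in \cite{GHW4}. For higher genus, blobbed topological recursion was conjectured in \cite{BHW} and proved for genus $0$ and $1$ in \cite{HW0,HW1}. A conjectural formula for all genera is given in \cite{HLW}. These works proceed genus by genus, whereas instantons are only visible in the sum over all genera. In two dimensions, where the model is super-renormalisable, Borel summability was obtained in \cite{Wang}.

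\medskip

In sec.~\ref{sec:setup} we split the $E_j$ at a scale $\ell$ and write the partition function as a Pfaffian over the finitely many low modes. All high modes are contained in one kernel $\cK(u,u')$. Section~\ref{sec:eq} characterises $\partial_u\log\cK$ by its poles. In sec.~\ref{sec:rec} we turn this characterisation into a contraction and show that the Borel transform of $\cK$ is holomorphic in a disc of radius proportional to $\ell^2$, uniformly in the cutoff. This is the step which excludes renormalons. In sec.~\ref{sec:main} the entries of the Pfaffian are reduced to matrix integrals of size one and two. Letting $\ell\to\infty$ then covers the whole Borel plane.

Several ingredients are known. The heat operator of sec.~\ref{sec:setup} is the intermediate field representation, used for the complex model in \cite{LSZ}. Schur's Pfaffian was brought into this model, for the eigenvalues of $\Phi$, by Borot and Wulkenhaar \cite{BW}. The kernel $\cK$ is a Baker function in the spirit of \cite{SeW}. The link between external fields and the Burgers equation is due to Matytsin \cite{Mat}. The reduction in sec.~\ref{sec:main} follows Bleistein \cite{Ble}, and for products of resurgent series we use Sauzin's estimates \cite{Sau}.

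\section{The Setup}\label{sec:setup}

\subsection{Matrix Integrals}

Let $0<E_1\le E_2\le\dots$ be an infinite sequence with
\begin{equation}\label{count}
\#\{j:\ E_j\le t\}\le C_0t^2\qquad\text{for all } t>0 .
\end{equation}
On four-dimensional Moyal space, after rescaling the field, the $E_j$ take the values $m+k$ with multiplicity $k+1$, where $k=0,1,\dots$ and $m>0$ is a mass parameter. For a positive $N\times N$ matrix $X$ we consider the formal power series
\[
Z_N(X):=\int_{\Phi=\Phi^*}d\Phi\;e^{-\Tr(X\Phi^2+\frac\lambda4\Phi^4)} .
\]
The size $N$ is the ultraviolet cutoff. The factor $N$ which multiplies the action in \cite{BHW} has been absorbed into $\Phi$ and $\lambda$.

We put $\eta:=\lambda/2$. All identities are identities of formal series in $\eta$. Words such as holomorphic, rational or pole refer to each coefficient, unless a Banach algebra is named. Limits $N\to\infty$ are taken coefficientwise.

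The heat operator $H:=e^{-\eta\partial^2/2}$ takes functions of $u$ to functions of $x$. For $q\in\C[[\eta]]$ it satisfies
\begin{equation}\label{comm}
H[uf]=(x-\eta\partial_x)Hf,\qquad H[e^{qu}f](x)=e^{qx-\eta q^2/2}(Hf)(x-\eta q).
\end{equation}
For $\kappa\in\C[[\eta]]$ and any number $k$ of variables let $\Delta(x):=\prod_{i<j}(x_j-x_i)$ and
\begin{equation}\label{tau}
I(u_1,\dots,u_k):=\prod_{i}\frac{e^{\kappa u_i}}{\sqrt{u_i}}\prod_{i<j}\frac{u_j-u_i}{u_j+u_i},\qquad \tau:=H^{\otimes k}I .
\end{equation}

\begin{lemma}\label{lem:heat}
If $X$ has eigenvalues $x_1,\dots,x_N$, then
$Z_N(X-\eta\kappa)=c_N\,e^{-\kappa\sum_i x_i}\,\tau(x)/\Delta(x)$, where $c_N$ does not depend on $X$.
\end{lemma}
\begin{proof}
The Laplacian $\sum_{k,l}\partial_{X_{kl}}\partial_{X_{lk}}$ multiplies $e^{-\Tr X\Phi^2}$ by $\Tr\Phi^4$. On conjugation invariant functions it equals $\Delta^{-1}(\sum_i\partial_{x_i}^2)\Delta$. Hence $\Delta Z_N=H^{\otimes N}[\Delta Z_N|_{\lambda=0}]$. The Gaussian integral $Z_N|_{\lambda=0}$ is proportional to $\prod_ix_i^{-1/2}\prod_{i<j}(x_i+x_j)^{-1}$. Now use \eqref{comm} with $q=\kappa$.
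\end{proof}

\subsection{Renormalisation}

We take the mass counterterm from the planar theory. There are unique series $\varepsilon_k,\varrho_k$, $k\le N$, such that
\begin{equation}\label{R}
R(z)=z+\lambda z\sum_{k=1}^N\frac{\varrho_k}{\varepsilon_k(\varepsilon_k+z)},\qquad R(\varepsilon_k)=E_k,\qquad \varrho_kR'(\varepsilon_k)=1 .
\end{equation}
From now on
\[
\kappa:=2\sum_{k=1}^N\frac{\varrho_k}{\varepsilon_k},\qquad S_1:=\sum_{k=1}^N\frac1{E_k},\qquad S_2:=\sum_{k=1}^N\frac1{E_k^2}.
\]
Then $R-\eta\kappa$ is the function which solves the planar model \cite{GHW,SW,BHW} for the bare matrix $E-\eta\kappa$. The normalisation condition is $R(0)=0$. The constant term of $\kappa$ is $2S_1$.

\begin{definition}\label{def:F}
For $E=\mathrm{diag}(E_1,\dots,E_N)$ and small Hermitian $J$, the renormalised free energy is
\[
\cF_N(J):=\log\frac{Z_N(E-\eta\kappa+J)}{Z_N(E-\eta\kappa)}+(\kappa-S_1)\Tr J-S_2\Tr\big(EJ+\tfrac12J^2\big).
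\]
Its Taylor coefficients at $J=0$ are, up to signs and factorials, the \emph{renormalised cumulants of $\Phi^2$}. We write $\Omega_q:=-\partial\cF_N/\partial J_{qq}|_{J=0}$.
\end{definition}

\begin{remark}
The last two terms are vacuum counterterms and only affect first and second cumulants. The derivatives in pairwise different $J_{qq}$ are the $\Omega_{q_1,\dots,q_m}$ of \cite{BHW}, up to normalisation and additive terms for $m\le2$. By \cite{DGMR}, the renormalisations of wave function and coupling are both absorbed by rescaling $\Phi$, which explains why $\lambda$ is kept fixed. We do not use that result; the existence of the limit $N\to\infty$ is proved below. For every $N$ the series $\kappa$ converges near $\lambda=0$, by the implicit function theorem.
\end{remark}

\subsection{Separation of Low and High Modes}

Fix an even number $n$, let $N>n$ and put $\sE:=(E_{n+1},\dots,E_N)$. We define
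\begin{align}
\cK_N(u,u')&:=\frac{e^{\kappa(u+u')}}{\tau(\sE)}\,H^{\otimes(N-n)}\Big[I(y)\prod_{j=n+1}^N\frac{y_j-u}{y_j+u}\,\frac{y_j-u'}{y_j+u'}\Big](\sE),\label{K}\\
T_N&:=H^{\otimes2}\Big[\frac1{\sqrt{uu'}}\,\frac{u'-u}{u'+u}\,\cK_N(u,u')\Big].\label{T}
\end{align}
In \eqref{K} the operators $H$ act on $y=(y_{n+1},\dots,y_N)$. Numerator and denominator are antisymmetric in $\sE$. After cancelling $\Delta(\sE)$, the quotient is holomorphic in $\sE$ also at coinciding values. The series $e^{-\kappa(u+u')}\cK_N$ is rational in $u,u'$, with poles only at the $-E_j$. Moreover,
\begin{equation}\label{Kprop}
\cK_N(u,u')=\cK_N(u',u),\qquad \cK_N(u,-u)=1,\qquad \cK_N\big|_{\lambda=0}=\frac{\Pi_N(u)\Pi_N(u')}{\Pi_N(-u)\Pi_N(-u')},
\end{equation}
where $\Pi_N(x):=e^{S_1x+S_2x^2/2}\prod_{j=n+1}^N(1-x/E_j)$. Since $\sum_jE_j^{-3}<\infty$ by \eqref{count}, $\Pi_N$ converges to an entire function $\Pi$ whose zeros are the $E_j$ with $j>n$.

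\begin{proposition}\label{prop:pf}
Let $J$ be supported in the upper $n\times n$ block, and let $x_1,\dots,x_n$ be the eigenvalues of that block of $E+J$. Then
\begin{equation}\label{Zred}
\cF_N(J)=\log\frac{\cZ_N(x_1,\dots,x_n)}{\cZ_N(E_1,\dots,E_n)},\qquad
\cZ_N(x):=\frac{\Pf\big(T_N(x_i,x_j)\big)_{i,j\le n}}{\Delta(x)\prod_{i\le n}\Pi_N(x_i)} ,
\end{equation}
and $\cZ_N$ is holomorphic near $(E_1,\dots,E_n)$.
\end{proposition}
\begin{proof}
By continuity at fixed $\kappa$ we may assume that the entries of $\sE$ are distinct. Schur's identity reads $\prod_{i<j}\frac{u_j-u_i}{u_j+u_i}=\Pf\big(\frac{u_j-u_i}{u_j+u_i}\big)$, where a last variable $u=\infty$ is appended if the number of variables is odd. Each term of a Pfaffian is a product over disjoint pairs, so $\tau(x,\sE)$ is again a Pfaffian. The block formula
\[
\Pf\begin{pmatrix}A&B\\-B^t&D\end{pmatrix}=\Pf(D)\,\Pf(A+BD^{-1}B^t)
\]
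shows that $\tau(x,\sE)/\tau(\sE)$ is an $n\times n$ Pfaffian. The case $n=2$ identifies its entries as $\tau(x_i,x_j,\sE)/\tau(\sE)=T_N(x_i,x_j)$. Insert this into Lemma~\ref{lem:heat} and Definition~\ref{def:F}.
\end{proof}

\section{Equations for the Kernel}\label{sec:eq}

\subsection{The Burgers Maps}

The heat operator acts on logarithmic derivatives by the Burgers flow.

\begin{definition}
Let $w$ be a series of holomorphic functions, $s=\pm1$ and $\hbar=\pm1$. We put
\[
B^s_\hbar w:=\hbar\,\partial\log\big(H^{s\hbar}e^{\frac1\hbar\int w}\big).
\]
For $\hbar=0$ we let $B^s_0w$ be the series $q$ determined by $q(x)=w(x-s\eta q(x))$.
\end{definition}

These maps are local, and $B^-_\hbar$ is inverse to $B^+_\hbar$. The coefficient of $\eta^k$ in $(B^s_\hbar-1)w$ is a differential polynomial in the coefficients of $w$ of order \emph{less than} $k$. Each of its monomials contains a derivative. In particular, if $w$ is rational and bounded at infinity, then so is $B_\hbar^sw$, with the same value at infinity and with no new pole locations.

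\subsection{The Planar Solution}

For a finite list of values $E_j$ let $\sigma(x):=\sum_j\frac1{x-E_j}$.

\begin{definition}\label{def:planar}
The \emph{planar solution} of the list is the even rational series $w$, with poles only at the $\pm E_j$ and with $w(\infty)=\kappa$, for which $B_0^+w-\sigma$ is holomorphic at every $E_j$.
\end{definition}

It exists and is unique. Indeed, the last condition prescribes the principal parts of each coefficient at the $E_j$ in terms of the lower coefficients.

\begin{lemma}\label{lem:w0}
The planar solution of $(E_1,\dots,E_N)$ satisfies $w(0)=0$.
\end{lemma}
\begin{proof}
With $R$ from \eqref{R}, put $u=\frac12(R(z)-R(-z))$ and
\[
w=\frac{R(z)+R(-z)}{\lambda}=\kappa+\sum_{k}\Big(\frac{\varrho_k}{z-\varepsilon_k}-\frac{\varrho_k}{z+\varepsilon_k}\Big).
\]
The substitution $z\mapsto u$ is odd and formally invertible. As a function of $u$, the series $w$ is even and rational with poles at the $\pm E_k$. It has $w(\infty)=\kappa$ and $w(0)=0$. Since $u+\eta w=R(z)$, the same expression as a function of $x=R(z)$ is $B_0^+w$. Finally, $\frac{\varrho_k}{z-\varepsilon_k}-\frac1{R(z)-E_k}$ is holomorphic for $\mathrm{Re}\,z>0$ by \eqref{R}. So $w$ is the planar solution.
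\end{proof}

\subsection{The Equations with All Genera Included}

Fix $u'$ different from all $\pm E_j$, $j>n$, and let $w(u):=\partial_u\log\cK_N(u,u')$. This series is rational, has poles only at these $\pm E_j$, and satisfies $w(\infty)=\kappa$. It need not be even, so we need two conditions. Put $\Psi(u):=\frac{u'-u}{u'+u}\cK_N(u,u')$ and
\begin{equation}\label{wpm}
\begin{split}
w_\pm(u)&:=\pm\partial_u\log\big(u^{-1/2}\Psi(\pm u)\big)=w(\pm u)+p_\pm(u),\\
p_\pm(u)&:=\frac1{u-u'}-\frac1{u+u'}\mp\frac1{2u}.
\end{split}
\end{equation}

\begin{proposition}\label{prop:glue}
Let $\sigma$ belong to the list $\sE$. For both signs, $B^+_{\pm1}w_\pm-\sigma$ is holomorphic at every entry $E_j$ of $\sE$.
\end{proposition}
\begin{proof}
By continuity at fixed $\kappa$ we may assume that the $E_j$ are distinct. We show that $H[u^{-1/2}\Psi(u)]$ vanishes at $E_j$, and that $H^{-1}[u^{-1/2}\Psi(-u)]$ has at most a simple pole there. At order $\eta^0$ the zero and the pole are exactly simple, so the assertion follows.

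Up to a factor independent of $u$, the series $u^{-1/2}\Psi(u)$ arises by applying $H$ in the $y_j$ to
\[
I(u,y)\,\frac{u-u'}{u+u'}\prod_j\frac{y_j-u'}{y_j+u'} .
\]
This function is antisymmetric under $u\leftrightarrow y_j$. After applying $H$ also in $u$, the result vanishes at $x=E_j$.

For $u^{-1/2}\Psi(-u)$ the corresponding function is
\[
\frac{e^{-\kappa u}}{\sqrt u}\,\frac{u'+u}{u'-u}\,I(y)\prod_k\frac{y_k+u}{y_k-u}\,\frac{y_k-u'}{y_k+u'} .
\]
Near $u=y_j=E_j$ it has a simple pole along $u=y_j$. In the residue, the factors $e^{-\kappa u}$, $\frac{u'+u}{u'-u}$ and $\frac{y_k+u}{y_k-u}$ with $k\ne j$ cancel, up to sign, against $e^{\kappa y_j}$, $\frac{y_j-u'}{y_j+u'}$ and $\frac{y_k-y_j}{y_k+y_j}$. Also $(uy_j)^{-1/2}(y_j+u)=2$ there. Hence the function is $\frac{c}{y_j-u}$ plus a holomorphic term, with $c$ independent of $u$ and $y_j$. The operator $H_u^{-1}H_{y_j}$ fixes $\frac1{y_j-u}$, because $\partial_u^2$ and $\partial_{y_j}^2$ agree on it.
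\end{proof}

\section{Recursive Solution}\label{sec:rec}

\subsection{Banach Algebras of Divergent Series}

For $\delta>0$ and $0<r\le\infty$ let
\[
\nu_k:=\prod_{i=1}^k\min\Big(\delta,\frac ri\Big),\qquad
\cA_{r,\delta}:=\Big\{f=\sum_kf_k\eta^k:\ \|f\|:=\sum_k|f_k|\nu_k<\infty\Big\}.
\]
Since $\nu_{j+k}\le\nu_j\nu_k$, this is a Banach algebra. Decreasing $r$ or $\delta$ decreases the norm. We have $\|\eta\|\le\delta$ and
\begin{equation}\label{nu}
(2j-1)!!\,\nu_j\le\min(2j\delta,\,2r)^j .
\end{equation}
For $r<\infty$ the ratio $k!\,\nu_k/r^k$ is eventually constant. Therefore
\begin{equation}\label{coeff}
\big|[\lambda^k]f\big|\le C_{r,\delta}\,\|f\|\,k!\,(2r)^{-k}.
\end{equation}
So $\hat f$ is holomorphic for $|\zeta|<2r$, \emph{however small $\delta$ is}.

Let $F=\sum_jF_j(u-x)^j$ be holomorphic on $|u-x|\le\rho$ with values in $\cA_{r,\delta}$, where $2r<\rho^2$. Then \eqref{nu} gives
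\begin{equation}\label{Hbound}
HF(x)=\sum_j(2j-1)!!\,(-\eta)^jF_{2j},\qquad \|HF(x)\|\le\frac{\sup\|F\|}{1-2r/\rho^2}.
\end{equation}
The next lemma is the non-linear counterpart of this bound. It is proved in Appendix~\ref{app:local}. In this section $C$ denotes absolute constants.

\begin{lemma}\label{lem:local}
There is an absolute constant $\theta_0>0$ with the following property. Let $M\rho^2\ge1$. Put $\theta:=M\delta$ if $\hbar=0$ and $\theta:=M\delta+r/\rho^2$ if $\hbar=\pm1$, and assume $\theta\le\theta_0$. Let $w,w^*$ be holomorphic on $|u-x_0|<\rho$ with values in $\cA_{r,\delta}$ and norms at most $M\rho$. Then, at the point $x_0$,
\begin{gather*}
\|(B_0^s-1)w\|\le C\theta M\rho,\qquad \|B^s_\hbar w-B_0^sw\|\le C\theta/\rho,\\
\|(B^s_\hbar-1)w-(B_\hbar^s-1)w^*\|\le C\theta\,\sup\|w-w^*\| .
\end{gather*}
\end{lemma}

\subsection{Bounds for the Planar Solution}

For a scale $\ell>0$ let $\jb x:=\ell+|x|$ and consider the nested closed wedges
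\[
W_k:=\Big(1-\frac k{10}\Big)\ell+\Big\{te^{i\phi}:\ t\ge0,\ |\phi|\le\frac{k\pi}{40}\Big\},\qquad k=0,\dots,6 .
\]
Thus $W_0=[\ell,\infty)$. Let $\Gamma_k$ be the positively oriented boundary of $W_k$, and put
\[
U:=\C\setminus(W_3\cup-W_3),\qquad V:=\mathrm{int}(W_3)\setminus W_1 .
\]
There is an absolute constant $\gamma\in(0,\frac12)$ such that
\begin{equation}\label{dist}
|x-y|\ge2\gamma(\jb x+\jb y)\qquad\text{for } x\in W_k,\ y\notin\mathrm{int}(W_{k+1}).
\end{equation}
We always apply Lemma~\ref{lem:local} on the disc of radius $\gamma\jb y$ about a point $y$ of $\Gamma_2$ or $\Gamma_4$. This disc lies in $V$ or in $U\cap W_5$, respectively. For functions on $U$, $V$ or $\Gamma_k$ we write $|f|_p:=\sup\jb x^{-p}\|f(x)\|$. We use the Cauchy integrals
\[
P_kf(x):=\frac1{2\pi i}\int_{\Gamma_k}\frac{f(y)\,dy}{y-x},\qquad
Q_kf(x):=\frac1{2\pi i}\int_{\Gamma_k}\frac{2x^2f(y)\,dy}{y(y^2-x^2)},
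\]
with $x\in U$ for $k=2$ and $x\in V$ for $k=4$. By \eqref{dist},
\begin{equation}\label{PQ}
|P_kf|_{-1/2}\le C|f|_{-1/2},\qquad |Q_kf|_1\le C|f|_1 .
\end{equation}

\begin{proposition}\label{prop:planar}
Let $w$ be the planar solution of a finite sublist of the $E_j$ contained in $[\ell,\infty)$, and let $v=B_0^+w$. Suppose that $\|w(0)\|\le a$ in $\cA_{\infty,\delta_0}$. Then $|w|_1\le M$ on $U$ and $|v|_1\le M$ on $V$, in $\cA_{\infty,\delta}$. Here $M$ and $\delta$ depend only on $a,\delta_0,\ell,C_0$.
\end{proposition}
\begin{proof}
Let $\sigma_e(x):=\sum_j\frac{2x^2}{E_j(x^2-E_j^2)}$. Outside $\pm W_1$, \eqref{dist} and \eqref{count} give
\[
|\sigma_e(x)|\le C\sum_j\frac{\jb x^2}{E_j(\jb x+E_j)^2}\le CC_0\jb x .
\]
The kernel of $Q_k$ equals $\frac1{y-x}+\frac1{y+x}-\frac2y$. Definition~\ref{def:planar} and the residue theorem give $Q_4v=v-\sigma_e$ on $V$. On $U$ they give $Q_2v=-\sigma_e$ and $Q_2w=w(0)-w$. Hence
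\begin{equation}\label{fixplanar}
v=\sigma_e+Q_4[B_0^+w]\ \text{ on } V,\qquad w=w(0)+\sigma_e-Q_2[(B_0^--1)v]\ \text{ on } U .
\end{equation}
For given $w(0)$, these equations determine the coefficients of $w$ and $v$ recursively. It is therefore enough to find a solution which obeys the bounds.

Read \eqref{fixplanar}, with the constant $w(0)$ held fixed, as a map $w\mapsto v\mapsto w^{\mathrm{new}}$ of holomorphic $\cA_{\infty,\delta}$-valued functions. Choose $M\ge\ell^{-2}$ with $|w(0)+\sigma_e|_1\le M/2$ and $|\sigma_e|_1\le M$. If $|w|_1\le M$ and $M\delta$ is small, Lemma~\ref{lem:local} and \eqref{PQ} give $|v|_1\le CM$ and $|w^{\mathrm{new}}|_1\le M/2+CM^2\delta$. The first step has Lipschitz constant $C$ and the second $CM\delta$. For small $\delta$ the map is a contraction of the ball $|w|_1\le M$. Finally replace $M$ by $CM$.
\end{proof}

\subsection{Comparison at Fixed Bare Mass}

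Two solutions with the same $\kappa$ differ by a function which vanishes at infinity. The equations for this difference need no subtraction and do not contain $\kappa$.

\begin{proposition}\label{prop:comp}
There is an absolute constant $c>0$ with the following property. Let $\bar w$ be the planar solution of a list in $[\ell,\infty)$ and $\bar v=B_0^+\bar w$, with $|\bar w|_1,|\bar v|_1\le M$ in $\cA_{\infty,\delta_0}$. Consider one of the following cases.
\begin{itemize}
\item[\textup{(a)}] $w$ is the planar solution, with the same $\kappa$, after deleting $n$ entries of the list. Put $r=\infty$.
\item[\textup{(b)}] The list is $\sE$, and $w=\partial_u\log\cK_N(u,u')$ with $u'\notin W_6\cup-W_6$. Put $r=c\ell^2$.
\end{itemize}
Then $|w-\bar w|_{-1/2}\le C(n+1)\ell^{-1/2}$ on $U$, in $\cA_{r,\delta}$. Here $\delta$ depends only on $M,\delta_0,\ell,n$.
\end{proposition}
\begin{proof}
In case (a) let $\hbar=0$ and $p_\pm=0$, and let $\varsigma(x)=-\sum\frac1{x-E_j}$ with the sum over the deleted entries. In case (b) let $\hbar=1$ and $\varsigma=0$, and take $p_\pm$ from \eqref{wpm}. Put
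\[
d:=w-\bar w,\qquad w_\pm(u):=\bar w(u)+d(\pm u)+p_\pm(u),\qquad v_\pm:=B^+_{\pm\hbar}w_\pm .
\]
The series $v_\pm-\bar v$ is rational and vanishes at infinity. By Definition~\ref{def:planar} and Proposition~\ref{prop:glue}, the sum of its principal parts in $W_5$ is $\varsigma$. Therefore
\begin{equation}\label{fix1}
v_\pm=\bar v+\varsigma+P_4\big[B^+_{\pm\hbar}w_\pm-B_0^+\bar w\big]\qquad\text{on } V,
\end{equation}
and $P_2[v_\pm-\bar v]=-\varsigma$ on $U$. The series $d$ is the sum of its principal parts at the $E_j$ and at the $-E_j$. Since $p_\pm$ is holomorphic on $W_5$, this says $d(u)=-\sum_\pm P_2[w_\pm-\bar w](\pm u)$. Inserting $w_\pm=B^-_{\pm\hbar}v_\pm$ and $\bar w=B_0^-\bar v$ gives
\begin{equation}\label{fix2}
d(u)=\sum_\pm\Big(\varsigma-P_2\big[(B^-_{\pm\hbar}-1)v_\pm-(B_0^--1)\bar v\big]\Big)(\pm u)\qquad\text{on } U .
\end{equation}
Again these equations determine all coefficients recursively. So it suffices to show that $d\mapsto v_\pm\mapsto d^{\mathrm{new}}$ is a contraction of a suitable ball.

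Put $b:=(n+1)\ell^{-1/2}$ and consider the ball $|d|_{-1/2}\le C_1b$, with an absolute constant $C_1$ to be chosen. We apply Lemma~\ref{lem:local} with $M$ replaced by $M':=C(M+C_1b\ell^{-3/2}+\ell^{-2})$. Its parameter is then at most $\theta:=M'\delta$ in case (a) and $\theta:=M'\delta+c/\gamma^2$ in case (b).

The inhomogeneous terms are $\varsigma$, $p_\pm$, $(B^+_{\pm\hbar}-B_0^+)\bar w$ and $(B^-_{\pm\hbar}-B_0^-)\bar v$. Where they are used, each is bounded by $C(n+1)\jb x^{-1}\le Cb\jb x^{-1/2}$, by \eqref{dist} and Lemma~\ref{lem:local}. The Lipschitz estimate of that lemma and \eqref{PQ} now give, successively,
\[
|v_\pm-\bar v|_{-1/2}\le C\big(|d|_{-1/2}+b\big),\qquad |d^{\mathrm{new}}|_{-1/2}\le Cb+C\theta\big(|d|_{-1/2}+b\big).
\]
In the same way, $d\mapsto d^{\mathrm{new}}$ has Lipschitz constant $C\theta$. Choose $C_1$ large and $c$ small, both absolute, and then $\delta$ small in terms of $M'$. This gives a contraction of the ball.
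\end{proof}

\subsection{Removal of the Cutoff}

From now on $\ell:=E_{n+1}$. Let $D$ be the open sector $-\frac\ell4+\{|\arg u|<\frac\pi5\}$. It contains the closed disc of radius $\ell/7$ about every point of $[0,\infty)$. Its boundary avoids $W_6\cup-W_6$.

\begin{theorem}\label{thm:kernel}
The limit $\cK=\lim_{N\to\infty}\cK_N$ exists locally uniformly on $D\times D$. For some $\delta>0$ it is a holomorphic function with values in $\cA_{c\ell^2,\delta}$, where $c$ is the absolute constant of Proposition~\ref{prop:comp}.
\end{theorem}
\begin{proof}
All bounds in this proof may depend on $n$ but are uniform in $N$.

\emph{Bounds outside the wedges.} We first work at the scale $E_1$. By Lemma~\ref{lem:w0}, Proposition~\ref{prop:planar} applies to the list $(E_1,\dots,E_N)$ with $a=0$. Proposition~\ref{prop:comp}(a) then bounds $\|\bar w(0)\|$, where $\bar w$ is the planar solution of $\sE$. Now pass to the scale $\ell$. Proposition~\ref{prop:planar} applies to $\bar w$, and Proposition~\ref{prop:comp}(b) gives
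\begin{equation}\label{dlogK}
\|\partial_u\log\cK_N(u,u')\|\le M\jb u\qquad\text{in }\cA_{c\ell^2,\delta},\quad\text{for } u,u'\notin W_6\cup-W_6 .
\end{equation}
The complement of $W_6\cup-W_6$ is star-shaped about $0$. By \eqref{Kprop}, $\cK_N$ is symmetric and $\cK_N(0,0)=1$. Integration of \eqref{dlogK} therefore gives $\|\cK_N\|\le\exp(M\jb u^2+M\jb{u'}^2)$ on this set, in particular on $\partial D\times\partial D$.

\emph{Bounds on $D\times D$.} The opening of $D$ is less than $\pi/2$, so $\mathrm{Re}(u^2)\ge|u|^2/C-C\ell^2$ on $\overline D$. For large $A$, the function $e^{-A(u^2+u'^2)}\cK_N$ is thus bounded in norm on $\partial D\times\partial D$. Each of its coefficients is holomorphic on $\overline D\times\overline D$ and tends to zero at infinity, because the coefficients of $\cK_N$ are rational functions times $e^{2S_1(u+u')}$. The partial sums of its norm are subharmonic in each variable. By the maximum principle, the bound holds on all of $D\times D$.

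\emph{Convergence.} The functions $\sigma_e$ converge as $N\to\infty$, and $\varsigma$ and $p_\pm$ do not depend on $N$. In each of the four applications above, \eqref{fixplanar} or \eqref{fix1} and \eqref{fix2} express every coefficient by integrals of differential polynomials in earlier ones. The uniform bounds supply integrable majorants. By induction and dominated convergence all coefficients converge pointwise, hence locally uniformly with their derivatives. So $\cK_N$ converges for $u,u'$ near $0$, and on $D\times D$ by Vitali's theorem. The norm bounds pass to the limit by Fatou's lemma. A locally bounded function with holomorphic coefficients obeys Cauchy's estimates in norm, so it is holomorphic with values in the algebra.
\end{proof}

We let $T$ and $\cZ$ be given by \eqref{T} and \eqref{Zred} with $\cK,\Pi$ in place of $\cK_N,\Pi_N$.

\section{Main Theorem}\label{sec:main}

The set $\Sigma$ in \eqref{Sigma} is closed, discrete and stable under addition. Let $\cR$ be the algebra of $\Sigma$-resurgent series in $\lambda$, see Appendix~\ref{app:res}. Let $\cG_r$ be the algebra of series whose Borel transform is holomorphic for $|\zeta|<r$, and
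\[
\cM_r:=\Big\{\text{finite sums }\sum_ia_if_i:\ a_i\in\cG_r,\ f_i\in\cR\Big\}.
\]
For a series without constant term, division by $\lambda$ differentiates the Borel transform. So it preserves $\cR$ and $\cG_r$. It also preserves $\cM_r$, as one sees by splitting off $\sum_ia_i(0)f_i$.

\subsection{Reduction to Matrix Integrals of Size One and Two}

The building blocks are
\[
\varphi_0:=H[u^{-1/2}],\qquad\varphi_1:=H[u^{1/2}],\qquad \varphi:=H^{\otimes2}\Big[\frac1{\sqrt{uu'}}\,\frac{u'-u}{u'+u}\Big].
\]

\begin{lemma}\label{lem:blocks}
All derivatives of $\varphi_0,\varphi_1$ at $E_a$ and of $\varphi$ at $(E_a,E_b)$ belong to $\cR$.
\end{lemma}
\begin{proof}
We have
\begin{equation}\label{phi0}
\varphi_0(x)=\frac1{\sqrt x}\sum_k\frac{(\frac14)_k(\frac34)_k}{k!}\Big(-\frac\lambda{x^2}\Big)^k,\qquad
\hat\varphi_0=\frac1{\sqrt x}\,\frac{d}{d\zeta}\,{}_2F_1\Big(\frac14,\frac34;1;-\frac\zeta{x^2}\Big).
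\end{equation}
All branches of $\hat\varphi_0$ and of its $x$-derivatives are singular at most at $\zeta\in\{0,-x^2\}$. The same holds for $\varphi_1=x\varphi_0-\eta\varphi_0'$.

Let $\partial,\partial'$ be the derivatives in the two arguments. The operator $\partial-\partial'$ maps $\frac1{\sqrt{uu'}}\frac{u'-u}{u'+u}$ to $(\partial+\partial')\frac1{\sqrt{uu'}}$. Together with \eqref{comm} this gives
\begin{equation}\label{firstorder}
\begin{split}
(\partial-\partial')\varphi&=g_1:=\varphi_0'(x)\varphi_0(x')+\varphi_0(x)\varphi_0'(x'),\\
\big(x+x'-\eta(\partial+\partial')\big)\varphi&=g_2:=\varphi_0(x)\varphi_1(x')-\varphi_1(x)\varphi_0(x').
\end{split}
\end{equation}
Homogeneity gives $(x\partial+x'\partial'+2\lambda\partial_\lambda+1)\varphi=0$. Eliminating $\partial\varphi$ and $\partial'\varphi$, we find
\[
\Big(\lambda^2\partial_\lambda+\frac\lambda2+\frac{(x+x')^2}2\Big)\varphi=g:=\frac{x+x'}2g_2+\frac\lambda4(x'-x)g_1 .
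\]
In the Borel plane this implies $\big(\zeta+\frac12(x+x')^2\big)\partial_\zeta\hat\varphi+\frac32\hat\varphi=\partial_\zeta\hat g$. At $(x,x')=(E_a,E_b)$ we have $g\in\cR$, and the only singular point of this linear equation lies in $\Sigma\setminus\{0\}$. Hence $\varphi(E_a,E_b)\in\cR$. The derivatives of $\varphi$ follow inductively from \eqref{firstorder}.
\end{proof}

\begin{proposition}\label{prop:T}
Let $\rho:=\ell/7$ and $r:=\min(c\ell^2,\rho^2/32)$. All derivatives of $T$ at the points $(E_a,E_b)$ belong to $\cM_{2r}$.
\end{proposition}
\begin{proof}
Write $\cA=\cA_{r,\delta}$. It is contained in $\cG_{2r}$ by \eqref{coeff}. Since $\cK(u,-u)=1$, the function $F:=(u'-u)\frac{\cK-1}{u+u'}$ is holomorphic on $D\times D$ with values in $\cA$, and
\[
T=\varphi+H^{\otimes2}\big[(uu')^{-1/2}F\big].
\]
The first term is covered by Lemma~\ref{lem:blocks}. By \eqref{comm}, applying powers of $\eta\partial$ and $\eta\partial'$ to the second term amounts to multiplying $F$ by a polynomial. As we may divide by $\lambda$, it suffices to show that $H^{\otimes2}[(uu')^{-1/2}F](E_a,E_b)\in\cM_{2r}$ for every holomorphic $F:D\times D\to\cA$.

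For $x\in\{E_a,E_b\}$ choose the centre $x_0=x$ if $x>\rho/2$ and $x_0=0$ otherwise. Put $m_k:=H[u^{-1/2}(u-x_0)^k](x)$. In the first case \eqref{Hbound} gives $m_k\in\cA$ with $\|m_k\|=O((\rho/2)^k)$.

In the second case \eqref{comm} gives
\[
m_0=\varphi_0(x),\qquad m_1=\varphi_1(x),\qquad m_{k+1}=xm_k-\eta\big(k-\tfrac12\big)m_{k-1}.
\]
So $m_k=\alpha_k\varphi_0(x)+\beta_k\varphi_1(x)$ with polynomials $\alpha_k,\beta_k$ in $\eta$. Both $\alpha_k$ and $x\beta_k$ are majorised coefficientwise by the solution of $h_{k+1}=xh_k+k\eta h_{k-1}$ with $h_0=1$, $h_1=x$. This solution is $h_k=\sum_j\binom k{2j}(2j-1)!!\,x^{k-2j}\eta^j$. By \eqref{nu},
\[
\|\alpha_k\|,\ x\|\beta_k\|\le(x+\sqrt{2r})^k\le(3\rho/4)^k .
\]

Now expand $F=\sum_{k,l}F_{kl}(u-x_0)^k(u'-x_0')^l$ about the two centres. Then $\|F_{kl}\|=O(\rho^{-k-l})$. At each order in $\eta$ we may apply $H^{\otimes2}$ termwise. The resulting sums over $k,l$ converge in $\cA$. We obtain an $\cA$-linear combination of at most four products of the series $1,\varphi_0,\varphi_1$ at $E_a$ and $E_b$.
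\end{proof}

\subsection{Resurgence}

\begin{theorem}\label{thm:main}
Assume \eqref{count}. Every renormalised cumulant of $\Phi^2$ converges as $N\to\infty$, order by order in $\lambda$. The limit $f$ is $\Sigma$-resurgent: $\hat f$ converges near $0$ and continues analytically along every path which starts at $0$ and afterwards avoids $\Sigma$. In particular, $\hat f$ is holomorphic on $\C\setminus(-\infty,-E_1^2]$.
\end{theorem}
\begin{proof}
Take any even $n$ such that the cumulant only involves indices up to $n$. The ordered eigenvalues in Proposition~\ref{prop:pf} satisfy $|x_i-E_i|\le\|J\|$. Hence the Taylor coefficients of $\cF_N$ up to a given order depend only on those of $\log\cZ_N$ at $(E_1,\dots,E_n)$ up to that order. The dependence is linear, with coefficients independent of $N$ and $\lambda$.

For large $N$, the denominator in \eqref{Zred} is a fixed product of linear forms which divides the Pfaffian, times a $\lambda$-independent function which converges to a limit that is non-zero at $(E_1,\dots,E_n)$. By Theorem~\ref{thm:kernel}, the Taylor coefficients of $\cZ_N$ thus converge to those of $\cZ$. Each of the latter is a finite complex linear combination of Taylor coefficients of the Pfaffian. So it lies in $\cM_{2r}$ by Proposition~\ref{prop:T}. Moreover, \eqref{Kprop} and Schur's identity give
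\begin{equation}\label{Z0}
\cZ(x)\big|_{\lambda=0}=\prod_{i\le n}\frac1{\sqrt{x_i}\,\Pi(-x_i)}\prod_{i<j\le n}\frac1{x_i+x_j}\ne0 .
\end{equation}
Therefore the limit $f$ exists and has the form $p/q$ with $p,q\in\cM_{2r}$ and $q(0)=1$.

The series $f$ does not depend on $n$. But $r$ is an absolute multiple of $E_{n+1}^2$, so it tends to infinity with $n$. Lemma~\ref{lem:quot} gives $f\in\cR$.
\end{proof}

\begin{remark}
The proof gives a finite description of every bounded part of the Borel plane. For each $r$, the cumulant is a rational function of finitely many of the series $\varphi_0(E_a)$, $\varphi_1(E_a)$, $\varphi(E_a,E_b)$, with coefficients in $\cG_r$. All Borel singularities of the four-dimensional theory thus come from integrals over $1\times1$ and $2\times2$ matrices.
\end{remark}

\subsection{The Large-Order Behaviour}

\begin{theorem}\label{thm:lipatov}
Assume \eqref{count} and $E_1<E_2$. As $k\to\infty$, the coefficient of $\lambda^k$ in $\lim_{N\to\infty}\Omega_1$ is given by \eqref{lipatov}. In particular, the series diverges and its Borel transform is singular at $-E_1^2$.
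\end{theorem}
\begin{proof}
\emph{Isolation of the lowest mode.} Take $n$ so large that $\rho>E_2$ and $2r>E_2^2$ in Proposition~\ref{prop:T}. Choose $r_1,\rho_1$ with $E_1<\sqrt{2r_1}<\rho_1<E_2$. Put $\epsilon=(E_2-\rho_1)/3$ and $\cA=\cA_{r_1,\delta}$, and let $D_1$ be the disc $|u-E_1|\le E_1+\epsilon$. Write
\[
T(x,x')=H[u^{-1/2}t(u,x')](x),\qquad t(u,\cdot):=H_{u'}\Big[\frac1{\sqrt{u'}}\,\frac{u'-u}{u'+u}\,\cK(u,u')\Big].
\]
If $x'$ is within $\epsilon$ of some $E_j$ with $j\ge2$, then $\mathrm{Re}\,u'\ge2\epsilon$ on the disc $|u'-x'|\le\rho_1$. By \eqref{Hbound}, $t(u,x')$ is holomorphic with values in $\cA$ for such $x'$ and for $u\in D_1$. The same holds for $T(x',x'')$ if both arguments are of this kind.

Expand the Pfaffian in \eqref{Zred} along its first row. Divide by the factors of the denominator which do not contain $x_1$, and set $x_j=E_j$ for $j\ge2$. These operations commute with $H$ in the first variable. We obtain
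\[
\cZ(x,E_2,\dots,E_n)=\frac{H[u^{-1/2}F](x)}{\Pi(x)\prod_{j=2}^n(E_j-x)}
\]
with $F$ holomorphic on $D_1$ and valued in $\cA$. By \eqref{Z0}, $F(u)|_{\lambda=0}$ is proportional to $\frac{\Pi(u)}{\Pi(-u)}\prod_{j=2}^n\frac{E_j-u}{E_j+u}$. Hence
\begin{equation}\label{ratio}
\frac{F(0)}{F(E_1)}\Big|_{\lambda=0}=e^{-2}\prod_{j\ge2}\frac{E_j+E_1}{E_j-E_1}e^{-2E_1/E_j}.
\end{equation}
The function $\tilde F:=F'-\frac{F-F(0)}{2u}$ is also holomorphic on $D_1$, and $(u^{-1/2}F)'=F(0)(u^{-1/2})'+u^{-1/2}\tilde F$. Up to a term independent of $\lambda$,
\begin{equation}\label{Om1}
\lim_{N\to\infty}\Omega_1=-\frac{F(0)\varphi_0'(E_1)+H[u^{-1/2}\tilde F](E_1)}{H[u^{-1/2}F](E_1)} .
\end{equation}

\emph{Subleading series.} Call a series subleading if its $\lambda^k$-coefficient is $O((k-1)!\,E_1^{-2k})$. Such series are closed under products, and under inverses when the constant term is non-zero. This follows from $\sum_{i=1}^{k-1}(i-1)!(k-i-1)!=O((k-2)!)$, by induction on $k$ in the case of inverses. Elements of $\cA$ are subleading by \eqref{coeff}.

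We claim that $H[u^{-1/2}F](E_1)$ is subleading. The radius of $D_1$ exceeds $E_1$, so the $j$-th Taylor coefficient of $u^{-1/2}F$ at $E_1$ has norm $O((j+1)^{-1/2}E_1^{-j})$. Also $2^{-j}(2j-1)!!=O(j!\,(j+1)^{-1/2})$. By \eqref{coeff} and the expansion in \eqref{Hbound}, the $\lambda^k$-coefficient is at most a constant times
\[
E_1^{-2k}\sum_{i+j=k}\frac{j!\,i!}{j+1}\Big(\frac{E_1^2}{2r_1}\Big)^i=O\big((k-1)!\,E_1^{-2k}\big).
\]
This proves the claim. It holds equally for $\tilde F$.

\emph{The leading term.} From \eqref{phi0} and $\Gamma(\frac14)\Gamma(\frac34)=\pi\sqrt2$ we get
\[
[\lambda^k]\varphi_0'(E_1)=-\frac{\sqrt2}{\pi E_1^{3/2}}\,\frac{(-1)^kk!}{E_1^{2k}}\Big(1+O\big(\tfrac1k\big)\Big).
\]
Multiplication by a subleading series multiplies this by its constant term, up to a subleading error, because $\sum_{i=1}^k(i-1)!(k-i)!=O((k-1)!)$. The constant term of the denominator in \eqref{Om1} is $E_1^{-1/2}F(E_1)|_{\lambda=0}$. With \eqref{ratio} we arrive at \eqref{lipatov}. The coefficients eventually alternate in sign, so $-E_1^2$ is a singular point by Pringsheim's theorem.
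\end{proof}

\section{Conclusion and Outlook}

We have shown that the quartic Kontsevich model in four dimensions has the Borel plane suggested by its classical solutions, and that renormalisation adds no singularity. The mechanism is visible in Proposition~\ref{prop:comp}. At fixed bare mass, the sum of all non-planar corrections decays at high energy, so the planar counterterm renormalises every genus. The modes above a scale $\ell$ then cannot produce singularities at distance less than a constant times $\ell^2$.

Several questions are not answered here. We have not treated the cumulants $G_{|\dots|}$ of $\Phi$ itself, which need a wave function renormalisation. They are determined by the $\Omega$'s through linear Dyson--Schwinger equations \cite{BHW}, and we expect the same singular set. We have not estimated the growth of the Borel transforms at infinity, so we make no claim about Borel summability. Theorem~\ref{thm:main} confines all singularities to $\Sigma$, but only the first one has been shown to occur and has been evaluated. Finally, self-duality is used in an essential way in Lemma~\ref{lem:heat}.

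\appendix

\section{Notations and Relations}

\begin{center}
\begin{tabular}{|c|p{0.68\textwidth}|}
\hline
\textbf{Symbol}&\textbf{Explanation}\\\hline
$N$, $n$, $\ell$&Cutoff, number of low modes, separating scale\\\hline
$\eta$, $H$&$\eta=\lambda/2$ and $H=e^{-\eta\partial^2/2}$\\\hline
$\kappa$&Planar counterterm; the bare matrix is $E-\eta\kappa$\\\hline
$\cK$, $T$, $\cZ$&Kernel of the high modes, entries of the Pfaffian, reduced partition function\\\hline
$B^s_\hbar$&Burgers maps; $\hbar=0$ is the planar case\\\hline
$\cA_{r,\delta}$&Banach algebra with $\|\eta\|\le\delta$ and Borel radius at least $2r$\\\hline
$\cR$, $\cG_r$, $\cM_r$&Resurgent series, series of Borel radius at least $r$, sums of their products\\\hline
\end{tabular}
\end{center}

\section{Recap of Resurgence}\label{app:res}

Let $\Sigma\subset\C$ be closed, discrete and stable under addition, with $0\in\Sigma$. The homotopy classes of paths which start at $0$ and afterwards avoid $\Sigma$ form, together with the constant path, a simply connected Riemann surface $\cS$ over $\C$. A series $f$ is \emph{$\Sigma$-resurgent} if $\hat f$ converges near $0$ and extends holomorphically to $\cS$. The space $\cR$ of these series is a Fr\'echet space for the seminorms $\|f\|_K=|f_0|+\max_K|\hat f|$, where $K\subset\cS$ is compact.

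\begin{theorem}[{\cite[Thm.~2]{Sau}}]\label{thm:sauzin}
$\cR$ is an algebra. For every compact $K\subset\cS$ there are a compact $K'\supset K$ and $C>0$ such that
\[
\|f_1\cdots f_k\|_K\le\frac{C^k}{j!}\|f_1\|_{K'}\cdots\|f_k\|_{K'}
\]
for all $f_1,\dots,f_k\in\cR$ of which $j$ have no constant term.
\end{theorem}

We need the following consequence.

\begin{lemma}\label{lem:quot}
Suppose that for every $r$ the series $f$ can be written as $p/q$ with $p,q\in\cM_r$ and $q(0)=1$. Then $f\in\cR$.
\end{lemma}
\begin{proof}
Let $O\subset\cS$ be a connected open neighbourhood of the origin with compact closure $K$, and take $K'$ from Theorem~\ref{thm:sauzin}. There are $L>0$ and a compact $K''$ such that every point of $K'$ is joined to the origin by a path in $K''$ of length at most $L$. For a polynomial $a$ and $g\in\cR$ we have
\[
\widehat{ag}(\zeta)=a_0\hat g(\zeta)+g_0\hat a(\zeta)+\int\hat a(\zeta-\xi)\hat g(\xi)\,d\xi ,
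\]
with the integral along such a path. Hence $\|ag\|_{K'}\le(1+L)\big(|a_0|+\max_{|\zeta|\le L}|\hat a|\big)\|g\|_{K''}$.

Choose $r>L$ and the corresponding $p,q$. Replace their factors from $\cG_r$ by the truncations at order $\lambda^m$. This gives $p_m,q_m\in\cR$ which are bounded in $\|\cdot\|_{K'}$ uniformly in $m$. By Theorem~\ref{thm:sauzin}, $p_m/q_m=\sum_jp_m(1-q_m)^j$ belongs to $\cR$ and is bounded in $\|\cdot\|_K$ uniformly in $m$. It agrees with $f$ up to order $\lambda^m$. By Montel's theorem, a subsequence of the Borel transforms converges on $O$, and the limit has Taylor series $\hat f$. The sets $O$ exhaust $\cS$.
\end{proof}

\section{Proof of Lemma~\ref{lem:local}}\label{app:local}

Let $|x-x_0|<\rho/4$, and let $y\in\cA_{r,\delta}$ with $\|y\|\le\rho/4$. The Taylor series of $w$ at $x_0$ defines $w(x+y)$, and Cauchy's estimates give
\begin{equation}\label{taylor}
\|w^{(k)}(x+y)\|/k!\le2^{k+1}M\rho^{1-k}.
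\end{equation}
For $M\delta\le\frac18$, the map $q\mapsto w(x-s\eta q)$ is therefore a contraction of the ball $\|q\|\le2M\rho$. Its fixed point is $q(x)=B_0^sw(x)$, and $\|q-w(x)\|\le8M^2\delta\rho$. This is the first estimate.

Now let $\hbar=\pm1$. Let $\mathcal{W}$ be a primitive of $w$ and $x_*=x-s\eta q(x)$. Apply the second identity in \eqref{comm}, with $\eta$ replaced by $s\hbar\eta$ and $q$ by $q(x)/\hbar$. This gives
\begin{gather*}
\big(H^{s\hbar}e^{\mathcal{W}/\hbar}\big)(x)=\exp\Big(\frac1\hbar\Big(\mathcal{W}(x_*)+\frac{s\eta q^2}2\Big)\Big)\,Y(x),\qquad
Y=\sum_{j\ge0}(2j-1)!!\,(-s\hbar\eta)^jc_{2j},\\
\text{where}\quad\sum_kc_ky^k=\exp\Big(\frac1\hbar\sum_{k\ge2}w^{(k-1)}(x_*)\frac{y^k}{k!}\Big).
\end{gather*}
The $x$-derivative of $\mathcal{W}(x_*)+s\eta q^2/2$ is $q$. Hence $B^s_\hbar w=B_0^sw+\hbar\,\partial\log Y$.

By \eqref{taylor}, the exponent defining the $c_k$ has norm at most $4M|y|^2$ for complex $|y|\le\rho/4$. Cauchy's estimate on the circle $|y|^2=\min(\frac j{4M},\frac{\rho^2}{16})$ gives, for $j\ge1$,
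\[
\|c_{2j}\|\le e^j\max\Big(\frac{4M}j,\frac{16}{\rho^2}\Big)^j .
\]
Together with \eqref{nu} this yields $\|Y-1\|\le\sum_{j\ge1}(32e\theta)^j$. For small $\theta$ we get $\|\log Y\|\le C\theta$ on $|x-x_0|<\rho/4$. So $\|\partial\log Y(x_0)\|\le C\theta/\rho$, which is the second estimate.

Finally, apply both estimates with $2M$ in place of $M$. All constructions above are uniform limits of holomorphic maps of $w$. So $w\mapsto(B^s_\hbar-1)w(x_0)$ is holomorphic on the ball $\sup\|w\|<2M\rho$. Since $M\rho^2\ge1$, it is bounded there by $C\theta M\rho$. By Cauchy's estimate its derivative has norm at most $C\theta$ on the ball $\sup\|w\|\le M\rho$. This is the third estimate. \hfill$\square$

\end{document}
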